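\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{hypothesis}{Hypothesis}[section]
\newtheorem{example}{Example}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
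\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\avg}[1]{\langle #1\rangle}
\newcommand{\TV}{\mathrm{TV}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Ergodicity of networks of rotors]{Ergodicity and relaxation times for
networks of rotors\\ on arbitrary graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study networks of classical rotors in which some sites are attached to Langevin
heat baths at arbitrary temperatures. Fast rotors decouple from their neighbors,
which makes even the existence of a steady state difficult to establish.
Our first result is that, under a nondegeneracy condition, there is a unique steady
state, approached at rate $\exp(-ct^{1/(2D)})$, where $D$ is the largest distance
from a site to the baths. The condition holds on every connected graph, with any
nonempty set of baths, for almost every choice of couplings. It holds for all
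nonconstant analytic couplings, including the cosine, on boxes of any dimension with
baths on their faces. Our second result is that the relaxation time from energy $E$
is $E^{2D+o(1)}$, so the exponent is optimal. The proofs lift Lyapunov functions
from averaged systems to the network by means of Poisson equations.
\end{abstract}

\maketitle

\section{Introduction}

Hamiltonian systems in contact with heat baths at unequal temperatures are the basic
microscopic models of heat conduction \cite{BLR}, and their steady states have
received much attention. Chains of oscillators whose couplings grow at least as fast
as the pinning are treated in \cite{EPR,RBT}, and networks in \cite{CEHR}, under a
controllability condition on the graph. When the pinning dominates, a highly excited
site oscillates so fast that it decouples from its neighbors and traps energy. In
this regime, existence for three oscillators is shown in \cite{HM}. Rotors are the
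extreme case of the regime. Chains of three and four rotors are treated in
\cite{CEP,CE}, with convergence at rate $e^{-c\sqrt t}$, and \cite{CP} shows that
this exponent is optimal for two rotors and one bath. A stretched exponential rate
for longer chains is conjectured in \cite{CE}. See \cite{GLM} for a recent survey of
oscillator chains.

In this paper, we consider rotors on a finite connected graph, with heat baths on an
arbitrary nonempty set of sites. Temperatures are arbitrary, and pinning potentials
and torques at the baths are allowed. We know of no published existence result out
of equilibrium for a lattice of rotors of dimension two or more with undamped
sites, or for any network of rotors with a site at distance two from the baths.

Networks present three obstacles that chains do not. The oscillations produced by
different fast rotors, or carried to a bath along different paths, interfere and may
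cancel. A fast rotor does not disconnect the graph, so the region between it and the
baths stays coupled to a bulk in which rotors spin at all speeds. Finally, the noise
need not control the network. We overcome all three with one condition,
Assumption~\ref{A}, which involves only the shortest paths issuing from the baths.

The result on ergodicity is Theorem~\ref{T1}. It gives a Lyapunov function, a unique
steady state and a rate of convergence. By Corollary~\ref{C1}, it applies to every
connected graph for almost all couplings. By Examples~\ref{Ex1} and \ref{Ex2}, it
applies to the standard cosine model on cubic lattices of any dimension and on the
triangular lattice. The result on relaxation times is Theorem~\ref{T2}. It shows
that the graph enters the exponent only through the largest distance to the baths.

The method comes from the work of Arapostathis, Pang and Zheng \cite{APZ} on fast
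regime switching, which builds on \cite{Kha}. There, a Lyapunov function of an
averaged process is turned into one for the full process by adding the solution of a
Poisson equation for the fast generator. Here the fast motion is a rotation of the
angles, and which directions are fast depends on the state. We carry out the lifting
for each possible set of resonances and glue the results. The averaged friction can
vanish at some angles. We repair this with a resolvent equation for the full
generator, and with an induction on the distance to the baths in which Lyapunov
functions at lower scales serve as correctors.

Several other ingredients have precedents. Correctors for fast oscillations in
chains were used in \cite{HM,CEP,CE}. Sums of exponentials, and averaging over the
thermal motion of damped rotors, appear in \cite{CE}. The decomposition into resonant
blocks goes back to Nekhoroshev \cite{Nek}, and the normal form with smooth cutoffs
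follows De Roeck and Huveneers \cite{DH}. The order of the friction on a fast rotor
in a deterministic chain was found in \cite{CEW}; see also \cite{DLS}. That unequal
couplings restore controllability on general graphs was observed for polynomial
networks in \cite{CE14}.

\subsection{Organization of the paper}
Section~\ref{S2} contains the model and the results, and Section~\ref{S3} contains
examples. Theorem~\ref{T1} and Corollary~\ref{C1} are proved in Section~\ref{S4},
and Theorem~\ref{T2} in Section~\ref{S5}. Irreducibility is verified in
Appendix~\ref{App}.

\subsection{Notation}
We write $\T=\R/2\pi\Z$. The vectors $e_i$ form the standard basis of $\R^N$, and
$\Pi_\Lambda$ is the orthogonal projection onto a subspace $\Lambda$. The Poisson
bracket is $\{f,g\}=\nabla_pf\cdot\nabla_qg-\nabla_qf\cdot\nabla_pg$. If $h$ has
mean zero on $\T$, then $h^{[m]}$ is its $m$-fold antiderivative with mean zero.
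The total variation distance is the supremum over Borel sets. The positive constants
$c$ and $C$ may change from line to line. They never depend on the state, or on the
scales and subspaces introduced in the proofs.

\section{Model and Results}\label{S2}

Consider a connected simple graph with sites $\{1,\dots,N\}$ and edge set $\cE$, and
a nonempty set $\cB$ of bath sites. We write $i\sim j$ for adjacent sites. The
\emph{depth} of a site is $\delta(i)=\dist(i,\cB)$, and $D=\max_i\delta(i)$.
On $\Omega=\T^N\times\R^N$, with points $x=(q,p)$, let
\[
H=\tfrac12|p|^2+U(q),\qquad
U(q)=\sum_{\{i,j\}\in\cE}W_{ij}(q_j-q_i)+\sum_iU_i(q_i),
\]
where $W_{ji}(\theta)=W_{ij}(-\theta)$. We add a constant so that $U\ge1$.
The process $X_t=(q(t),p(t))$ solves
\begin{equation}\label{sde}
dq_i=p_i\,dt,\qquad
dp_i=-\partial_iU\,dt+\mathbf 1_{\cB}(i)\bigl[(\tau_i-\gamma_ip_i)\,dt
+\sqrt{2\gamma_iT_i}\,dw_i\bigr],
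\end{equation}
with independent Brownian motions $w_b$, $b\in\cB$. The following is in force
throughout.

\begin{hypothesis}\label{H}
The couplings $W_{ij}\colon\T\to\R$ are real analytic and nonconstant, and the
$U_i\colon\T\to\R$ are smooth. For $b\in\cB$ we have $\gamma_b>0$, $T_b>0$ and
$\tau_b\in\R$. At least one site is undamped, that is, $D\ge1$.
\end{hypothesis}

The drift in \eqref{sde} is globally Lipschitz, so solutions exist for all time. We
denote the transition kernel by $P^t$ and set $T_{\max}=\max_bT_b$. The generator is
\[
\cL f=\{H,f\}+\sum_{b\in\cB}\bigl[(\tau_b-\gamma_bp_b)\partial_{p_b}f
+\gamma_bT_b\partial_{p_b}^2f\bigr].
\]

\begin{definition}
A finite family $(W_e)$ of smooth functions on $\T$ is \emph{independent} if the
functions $t\mapsto W_e'(n_et+\theta_e)$ are linearly independent for all nonzero
integers $n_e$ and all real $\theta_e$.
\end{definition}

A single nonconstant function forms an independent family. Independence passes to
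subfamilies and does not depend on the orientation of the edges.

\begin{assumption}\label{A}
For every $d\in\{1,\dots,D\}$ and every nonempty set $J$ of sites of depth $d$,
there is $b\in\cB$ such that the set
\[
\fF(b,J)=\{(i,j)\colon j\in J,\ i\sim j,\ \dist(b,i)=d-1\}
\]
is nonempty and the family $(W_{ij})_{(i,j)\in\fF(b,J)}$ is independent.
\end{assumption}

Thus $\fF(b,J)$ consists of the last edges of the paths of length $d$ from $b$ to
$J$. Note that $\delta(i)=d-1$ whenever $(i,j)\in\fF(b,J)$.

\subsection{Subgeometric ergodicity}

\begin{theorem}\label{T1}
Grant Assumption~\ref{A}, and let $0<\beta<1/T_{\max}$. There exist a function
$V\in C^2(\Omega)$ with $V\ge1$, a compact set $\cK$, and constants $c,C>0$ and
$\varsigma\in(0,1)$ such that
\begin{equation}\label{lyap}
|\log V-\beta H|\le CH^{1-\varsigma},\qquad
\cL V\le C\mathbf 1_{\cK}-cH^{1-2D}V.
\end{equation}
Moreover, \eqref{sde} has a unique invariant probability measure $\pi$. It has a
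smooth density, $\int e^{\beta H}d\pi<\infty$, and
\begin{equation}\label{rate}
\|P^t(x,\cdot)-\pi\|_{\TV}\le Ce^{\beta H(x)}\exp\bigl(-ct^{1/(2D)}\bigr)
\qquad\forall\,x\in\Omega,\ t\ge0.
\end{equation}
\end{theorem}

Assumption~\ref{A} places no restriction on the graph, as the next result shows.

\begin{corollary}\label{C1}
Fix any connected graph, any nonempty set $\cB$ with $D\ge1$, and any real analytic
functions $W_e^0$, $e\in\cE$. Let
\[
W_e(\theta)=W^0_e(\theta)+\sum_{m=1}^{|\cE|}
\bigl(u_{e,m}\cos m\theta+v_{e,m}\sin m\theta\bigr).
\]
For Lebesgue almost every $(u,v)$, Assumption~\ref{A} is satisfied. For such
$(u,v)$, the conclusions of Theorem~\ref{T1} hold for all pinning potentials,
friction constants, temperatures and torques.
\end{corollary}

\subsection{Relaxation times}
Define the relaxation time from energy $E$ by
\[
t_{\rm rel}(E)=\inf\Bigl\{t\ge0\colon
\sup_{H(x)\le E}\|P^t(x,\cdot)-\pi\|_{\TV}\le\tfrac12\Bigr\}.
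\]

\begin{theorem}\label{T2}
Grant Assumption~\ref{A}. There is $C>0$ such that, for every $\epsilon>0$,
\[
E^{2D-\epsilon}\le t_{\rm rel}(E)\le CE^{2D}
\qquad\text{for all sufficiently large }E.
\]
In particular, \eqref{rate} is false if $1/(2D)$ is replaced by a larger exponent,
whatever the constants $\beta$, $c$ and $C$.
\end{theorem}

\begin{remark}
The lower bound concerns the worst initial state of a given energy. We do not prove
a lower bound for a fixed initial state. We also leave open the non-generic networks
that violate Assumption~\ref{A}. Example~\ref{Ex4} shows that some assumption is
needed.
\end{remark}

\section{Examples}\label{S3}

\begin{example}[Boxes in any dimension]\label{Ex1}
Consider the box $\prod_{r=1}^m\{1,\dots,n_r\}\subset\Z^m$ with nearest neighbor
edges. Let $\cB$ be a nonempty union of faces, with $D\ge1$. Given $J$ of depth $d$,
choose $j\in J$ and let $b$ be its projection onto a nearest face in $\cB$. A site
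of depth $d$ is at distance at least $d$ from that face. So the only path of length
$d$ from $b$ to $J$ is the straight segment to $j$, and $\fF(b,J)$ is a single edge.
Hence Assumption~\ref{A} holds for all couplings in Hypothesis~\ref{H}, and in
particular for $W_{ij}=-\cos$.

In the usual geometry for Fourier's law, the baths occupy the two faces orthogonal
to the first axis. The exponent in \eqref{rate} is then $1/(2\lceil n_1/2\rceil-2)$,
whatever the dimension and the cross section. The case $m=1$ gives, for analytic
couplings, the stretched exponential convergence expected in \cite{CE}.
\end{example}

\begin{example}[The triangular lattice]\label{Ex2}
Take the sites $(y,z)\in\{0,\dots,n_1\}\times\{0,\dots,n_2\}$ with $n_1\ge2$, joined
when they differ by $\pm(1,0)$, $\pm(0,1)$ or $\pm(1,-1)$. Put baths on the columns
$y=0$ and $y=n_1$. Let $J$ have depth $d$. After a point reflection, we may suppose
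that $J$ meets the column $y=d$. Let $(d,z_0)$ be the lowest site of $J$ in this
column, and take $b=(0,z_0)$. A path of length $d$ from $b$ to $J$ increases $y$ at
each step, so it never increases $z$. It is therefore horizontal, and $\fF(b,J)$ is
again a single edge. Assumption~\ref{A} holds for all couplings in
Hypothesis~\ref{H}.
\end{example}

\begin{example}[Point contacts]\label{Ex3}
Attach one hot and one cold bath to opposite corners of $\{1,\dots,n\}^2$, with
$n\ge3$. Then $D=n-1$, and many shortest paths lead from a bath to a typical site.
The controllability condition of \cite{CEHR} fails, since each bath site has two
undamped neighbors. By Corollary~\ref{C1}, almost every trigonometric perturbation
of the cosine model of degree $|\cE|$ has a unique steady state, and the exponent is
$1/(2n-2)$.
\end{example}

\begin{example}[Failure without Assumption~\ref{A}]\label{Ex4}
Join a bath site $1$ to sites $2$ and $3$ by the same coupling $W$, with no pinning
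and no torque. The set $\{q_2=q_3,\ p_2=p_3\}$ is invariant. On it the system
reduces to two rotors, with moments of inertia $1$ and $2$ and coupling $2W$. The
Gibbs measures of the full and of the reduced system are distinct invariant measures.
\end{example}

\section{Proofs of Theorem~\ref{T1} and Corollary~\ref{C1}}\label{S4}

Fix $\beta\in(0,1/T_{\max})$. Let
$\Gamma(f,g)=\sum_b\gamma_bT_b\,\partial_{p_b}f\,\partial_{p_b}g$, and define
\[
\cH F=\cL F+\beta\,\Gamma(F,F)=\beta^{-1}e^{-\beta F}\cL e^{\beta F}.
\]
The map $F\mapsto\cH F$ is convex and is unchanged when a constant is added to $F$.
Since $\beta T_b<1$,
\begin{equation}\label{HH}
\cH H=\sum_b\bigl[\gamma_bT_b+\tau_bp_b-\gamma_b(1-\beta T_b)p_b^2\bigr]
\le C-c\sum_bp_b^2 .
\end{equation}
If $e^{\beta F}=\sum_\alpha\chi_\alpha e^{\beta F_\alpha}$ is a locally finite sum,
the product rule gives
\begin{equation}\label{patch}
\cH F=\sum_\alpha e^{\beta(F_\alpha-F)}\bigl[\chi_\alpha\cH F_\alpha
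+\beta^{-1}\cL\chi_\alpha+2\Gamma(\chi_\alpha,F_\alpha)\bigr].
\end{equation}

\begin{definition}
Let $M_d=\max\{|p_i|\colon\delta(i)\le d\}$. For $b\in\cB$ and a site $i$ of depth
$l$, let
\[
A_{bi}(q)=\sum\ \prod_{r=1}^lW''_{i_{r-1}i_r}(q_{i_r}-q_{i_{r-1}}),
\]
where the sum is over all paths $b=i_0,i_1,\dots,i_l=i$.
\end{definition}

Along such a path $\delta(i_r)=r$. Thus $A_{bi}$ depends only on angles of depth at
most $l$. It vanishes unless $\dist(b,i)=\delta(i)$, and $A_{bb}=1$. It is the
coefficient with which a small fast oscillation of site $i$ is transmitted to $b$.

\subsection{Nondegeneracy}
The first lemma excludes cancellations, uniformly over all frequency ratios.

\begin{lemma}\label{L1}
Let $(W_e)$ be an independent family, $m\ge0$, and $h_e=(W_e')^{[m]}$. There is
$c>0$ such that
\[
\frac1{2\pi}\int_0^{2\pi}\Bigl(\sum_ec_eh_e(n_et+\theta_e)\Bigr)^2dt
\ge c\sum_ec_e^2
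\]
for all real $c_e$ and $\theta_e$ and all nonzero integers $n_e$.
\end{lemma}

\begin{proof}
Differentiating $m$ times shows that the functions $h_e(n_et+\theta_e)$ are linearly
independent, so their Gram matrix is positive definite. If $n_e/n_{e'}=u/v$ in
lowest terms, its $(e,e')$ entry is
\[
\sum_{k\ne0}\hat h_e(kv)\,\overline{\hat h_{e'}(ku)}\,
e^{\mathrm ik(v\theta_e-u\theta_{e'})} .
\]
This tends to zero as $|u|+|v|\to\infty$, uniformly in the phases.

Suppose that the least eigenvalue tends to zero along a sequence of parameters. Pass
to a subsequence along which the phases converge in $\T$, and each ratio
$n_e/n_{e'}$ is either constant or eventually leaves every finite set. Having a
constant ratio is an equivalence relation. The Gram matrices converge to a block
diagonal matrix with one block for each class. Each block is the Gram matrix of a
subfamily with fixed integers and phases, so it is positive definite. This is a
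contradiction.
\end{proof}

For a set of sites $S\supset\cB$, the \emph{subnetwork} on $S$ is obtained by
deleting all other sites and their edges. Let $Y_0$ be its drift vector field. Let
$\fM$ be the $C^\infty$-module generated by the $\partial_{p_b}$, $b\in\cB$, and
their iterated Lie brackets with each other and with $Y_0$. It is closed under
brackets, and under brackets with $Y_0$.

\begin{lemma}\label{L2}
If $S$ contains all sites of depth at most $l$, then
$\partial_{q_i},\partial_{p_i}\in\fM$ whenever $\delta(i)\le l$.
\end{lemma}

\begin{proof}
Since $[\partial_{p_i},Y_0]=\partial_{q_i}-\mathbf 1_\cB(i)\gamma_i\partial_{p_i}$,
it suffices to treat $\partial_{p_i}$. The claim holds at depth $0$. Suppose it holds
below depth $d\le l$, and suppose that
$J=\{j\colon\delta(j)=d,\ \partial_{p_j}\notin\fM\}$ is nonempty. Take $b$ from
Assumption~\ref{A} and an edge $(i,j_0)\in\fF(b,J)$. Bracketing $Y_0$ repeatedly
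with $\partial_{q_i}$, and discarding terms in $\fM$, we get
\[
\sum_{j\in J,\ j\sim i}W_{ij}^{(k)}(q_j-q_i)\,\partial_{p_j}\in\fM
\qquad\forall\,k\ge2 .
\]
The edges in this sum belong to $\fF(b,J)$. The matrix
$(W_{ij}^{(k)}(q_j-q_i))_{k,j}$ has full column rank at each $q$. Otherwise, by
analyticity, a nontrivial combination $\sum_jc_jW_{ij}'(t+q_j-q_i)$ would be constant
in $t$, and hence zero because it has mean zero. By compactness, finitely many rows
give full rank at every $q$, and the resulting matrix has a smooth left inverse.
Hence $\partial_{p_{j_0}}\in\fM$, a contradiction.
\end{proof}

The next lemma provides a corrector that replaces $A_{bi}^2$ by a positive function.
Its lower bound is uniform in the speeds of all deeper sites.

\begin{lemma}\label{L3}
There is $\kappa>0$ with the following property. If $\dist(b,i)=\delta(i)=l$, then
\[
\psi_{bi}=\int_0^\infty e^{-\kappa t}P^t(A_{bi}^2)\,dt
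\]
is bounded together with its first two derivatives, and solves
$\cL\psi_{bi}=\kappa\psi_{bi}-A_{bi}^2$. Moreover,
$\inf\{\psi_{bi}(x)\colon M_l\le R\}>0$ for every $R>0$.
\end{lemma}

\begin{proof}
The noise is additive and the derivatives of the drift are bounded. So the first two
derivatives of $X_t$ with respect to $X_0$ are bounded by $Ce^{Ct}$, and the first
assertions hold for large $\kappa$.

We next check that $A_{bi}\not\equiv0$. This is clear if $l=0$. Otherwise fix a
path $i_0,\dots,i_l$ from $b$ to $i$. Choose nonzero integers $n_1,\dots,n_l$ of
alternating signs with $\hat W_{i_{r-1}i_r}(n_r)\ne0$. The vector
$k=\sum_rn_r(e_{i_r}-e_{i_{r-1}})$ has a nonzero entry at each site of the path.
Every other path in the definition of $A_{bi}$ misses one of these sites, and so
does not contribute to the harmonic $k$. Since $k$ determines the $n_r$, the
corresponding Fourier coefficient of $A_{bi}$ is
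$\prod_r(-n_r^2\hat W_{i_{r-1}i_r}(n_r))\neq0$.

Suppose that $\psi_{bi}(x^n)\to0$ with $M_l(x^n)\le R$. Along a subsequence, the
angles converge, and each momentum either converges or tends to $\pm\infty$. The set
$S$ of sites of the first kind contains all sites of depth at most $l$. Solve
\eqref{sde} from each $x^n$ with the same Brownian path. For adjacent sites
$v\in S$ and $j\notin S$,
\[
p_j(0)\int_0^tW'_{vj}(q_j-q_v)\,ds=\bigl[W_{vj}(q_j-q_v)\bigr]_0^t
-\int_0^tW'_{vj}(q_j-q_v)\,\bigl(p_j(s)-p_j(0)-p_v(s)\bigr)\,ds .
\]
The forces are bounded and $j\notin\cB$, so the right side is bounded on bounded
time intervals, uniformly in $n$. Hence the integrated force of $j$ on $v$ tends to
zero locally uniformly. By Gronwall's inequality, the coordinates in $S$ converge to
a solution $X^S$ of the subnetwork on $S$. By dominated convergence and continuity
of paths, almost surely $A_{bi}(X^S_t)=0$ for all $t$.

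Consider the ideal of smooth functions that almost surely vanish along $X^S$. If $f$
is in it, then the martingale and the drift in It\^o's formula for $f(X^S_t)$ both
vanish. So the ideal is preserved by each $\partial_{p_{b'}}$, $b'\in\cB$, and by the
generator, and hence by $Y_0$. It is therefore preserved by $\fM$. By
Lemma~\ref{L2}, all derivatives of $A_{bi}$ vanish at $X^S_0$. Since $A_{bi}$ is
analytic and not identically zero, this is a contradiction.
\end{proof}

\subsection{Averaging on a resonant block}

\begin{definition}\label{D2}
Fix $s\in(0,1)$. A \emph{block} consists of a proper subspace $\Lambda\subset\R^N$,
spanned by integer vectors and containing $e_b$ for all $b\in\cB$, and of numbers
$K,\rho,\mu\ge1$ with
\[
\mu^s\le K,\qquad 2K\rho\le\mu .
\]
Its \emph{depth} is $d=\min\{\delta(j)\colon e_j\notin\Lambda\}\in\{1,\dots,D\}$.
With $\omega=p-\Pi_\Lambda p$, its \emph{domain} is
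\[
\cO_\Lambda=\bigl\{(q,p)\colon|\Pi_\Lambda p|\le\rho,\ \
|k\cdot\omega|\ge3\mu\text{ for all }k\in\Z^N\setminus\Lambda
\text{ with }|k|\le K\bigr\}.
\]
\end{definition}

The following proposition is the lifting step. It corrects the energy
$\frac12|\omega|^2$ of the fast motion so that its drift equals the averaged
friction, up to a small error. The estimates require no upper bound on $|\omega|$.

\begin{proposition}\label{P1}
For each $s\in(0,1)$ there are $c_0,C,\mu_0>0$ with the following property. For every
block of depth $d$ with $\mu\ge\mu_0$, there exist a smooth function $F_\Lambda$ on
a neighborhood of $\cO_\Lambda$, a bath $b$, and sites $i,j$ with
$\dist(b,i)=\delta(i)=d-1$, $\delta(j)=d$ and $e_j\notin\Lambda$, such that on
$\cO_\Lambda$
\begin{gather}
\bigl|F_\Lambda-H+\tfrac12|\Pi_\Lambda p|^2\bigr|\le C,\qquad
\max_{b'\in\cB}|\partial_{p_{b'}}F_\Lambda|\le C\mu^{1-2d},\label{P1a}\\
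-C\mu^{2-4d}\le\cH F_\Lambda\le-c_0A_{bi}^2\,\omega_j^{2-4d}+C\rho\mu^{1-4d}.
\label{P1b}
\end{gather}
\end{proposition}

\begin{proof}
We write $f\in S^a$ if
$|\partial_q^\alpha\partial_p^{\alpha'}f|\le C_{\alpha,\alpha'}\mu^{a-|\alpha'|}$ for
all multi-indices, with constants that do not depend on the block. Equivalently, the
Fourier coefficients in $q$ satisfy
$|\partial_p^{\alpha'}\hat f_k|\le C_{\alpha',m}(1+|k|)^{-m}\mu^{a-|\alpha'|}$ for all
$\alpha'$ and $m$. We have $S^aS^{a'}\subset S^{a+a'}$ and
$\{S^a,S^{a'}\}\subset S^{a+a'-1}$. The \emph{tail} of $f\in S^a$ is the part of its
Fourier series with $|k|>K$. Since $K\ge\mu^s$, a tail belongs to $S^{-m}$ for every
$m$. Let $\cA=p\cdot\nabla_q$.

\smallskip\noindent\emph{Step 1: normal form.}
We claim that for each $n\ge0$ there is a symplectic diffeomorphism
$\Phi(q,p)=(q+\xi,p+\eta)$ of $\Omega$, with $\xi\in S^{-2}$ and $\eta\in S^{-1}$,
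such that
\[
H\circ\Phi=\tfrac12|p|^2+Z+R,\qquad Z\in S^0,\quad R\in S^{-2n},\quad
\hat Z_k(p)=0\ \text{ if }|k\cdot p|\ge\mu .
\]
For $n=0$ take $\Phi=\mathrm{id}$, $Z=0$ and $R=U$. For the inductive step, let
$\zeta$ be smooth and even, equal to $1$ near $0$ and supported in $[-1,1]$. Put
\[
R^\flat=\sum_k\zeta\Bigl(\frac{k\cdot p}\mu\Bigr)\hat R_ke^{\mathrm ik\cdot q}
\in S^{-2n},\qquad
\chi=\sum_k\frac{1-\zeta(k\cdot p/\mu)}{\mathrm ik\cdot p}\,
\hat R_ke^{\mathrm ik\cdot q}\in S^{-2n-1}.
\]
Then $\cA\chi=R-R^\flat$. Let $\varphi_t$ be the Hamiltonian flow of $\chi$. In the
variables $(q,p/\mu)$, its vector field is $O(\mu^{-2n-2})$ with all derivatives. So
the same is true of $\varphi_t-\mathrm{id}$ for $0\le t\le1$, and
$f\circ\varphi_t-f\in S^{a-2n-2}$ for $f\in S^a$. Therefore
\[
H\circ\Phi\circ\varphi_1=\tfrac12|p|^2-\int_0^1(R-R^\flat)\circ\varphi_t\,dt
+(Z+R)\circ\varphi_1=\tfrac12|p|^2+Z+R^\flat+S^{-2n-2}.
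\]
This proves the claim. We use it with $n=2D$, and write $\hat H=H\circ\Phi$.

\smallskip\noindent\emph{Step 2: the fast Poisson equation.}
From now on all estimates are on the open set $\cO'$ where $|\Pi_\Lambda p|<2\rho$
and $|k\cdot\omega|>2\mu$ for all $k\in\Z^N\setminus\Lambda$ with $|k|\le K$. For
large $\mu$, it contains $\Phi^{-1}(\cO_\Lambda)$. On $\cO'$ we have
$\Pi_\Lambda p\in S^1$, and $|k\cdot p|>\mu$ for the same vectors $k$.

Let $\avg f$ be the average of $f$ over translations of $q$ by the subtorus tangent
to $\Lambda^\perp$. This retains the harmonics $k\in\Lambda$. Put
$\tilde f=f-\avg f$. We call $f$ \emph{slow} if $f=\avg f$, and \emph{oscillating} if
$\avg f=0$. Functions of $p$ and of the angles of depth less than $d$ are slow.
Multiplication by a slow function, and the bracket with a slow function, commute
with $\avg\cdot$. On $\cO'$ the oscillating part of $Z$ is a tail, so
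\[
\hat H=\tfrac12|p|^2+\bar U+\tilde U,\qquad
\bar U\in S^0\text{ slow},\quad\tilde U\in S^{-4D}\text{ oscillating}.
\]
The Poisson equation for $\cA$ is solved by
\[
\cI f=\sum_{k\notin\Lambda,\ |k|\le K}\frac{\hat f_k}{\mathrm ik\cdot p}\,
e^{\mathrm ik\cdot q}.
\]
Indeed, $\cI$ maps $S^a$ into $S^{a-1}$, and $\cA\cI f=\cI\cA f$ differs from
$\tilde f$ by a tail.

\smallskip\noindent\emph{Step 3: transmission of oscillations to the baths.}
Since $\Phi$ is symplectic, $\{\hat H,q_i+\xi_i\}=p_i+\eta_i$ and
$\{\hat H,p_i+\eta_i\}=-\partial_iU(q+\xi)$. Let $f_i$ be the oscillating part of
$-\partial_iU(q+\xi)$. Taking oscillating parts and applying $\cI$, we obtain
\[
\tilde\eta_i=\cI f_i-\cI\{\bar U,\tilde\eta_i\}+S^{-4D-1},\qquad
\tilde\xi_i=\cI\tilde\eta_i-\cI\{\bar U,\tilde\xi_i\}+S^{-4D-2}.
\]
The operator $\cI\{\bar U,\cdot\}$ lowers the order by two. Iterating these
identities finitely many times shows that, for $0\le r<d$,
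\begin{equation}\label{boot}
f_i\in S^{-2r}\quad\Longrightarrow\quad
\tilde\eta_i=\cI f_i+S^{-2r-3},\quad\tilde\xi_i=\cI^2f_i+S^{-2r-4}.
\end{equation}

We claim that $f_i\in S^{-2r}$ whenever $\delta(i)\le d-1-r$. This is clear for
$r=0$. Assume it for some $r\le d-2$, and let $\delta(i)\le d-2-r$. The function
$\partial_iU$ depends only on the $q_l$ with $l=i$ or $l\sim i$. These sites have
depth at most $d-1-r$. Hence $\tilde\xi_l\in S^{-2r-2}$ by \eqref{boot}, and both
$\partial_iU(q+\avg\xi)$ and $\partial_l\partial_iU(q)$ are slow. Taylor's formula
gives
\[
f_i=-\sum_l\partial_l\partial_iU(q)\,\tilde\xi_l+S^{-2r-4},
\]
which proves the claim for $r+1$. It follows that $\tilde\xi_l\in S^{-2r-4}$ when
$\delta(l)\le d-2-r$. So the last formula improves to
\begin{equation}\label{rec}
f_i=\sum_{l\sim i,\ \delta(l)=\delta(i)+1}W''_{il}(q_l-q_i)\,\tilde\xi_l+S^{-2r-4}
\qquad\text{if }\delta(i)=d-2-r .
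\end{equation}
Let $J=\{j\colon\delta(j)=d,\ e_j\notin\Lambda\}$. The recursion starts from
\begin{equation}\label{start}
f_i=\sum_{j\sim i,\ j\in J}W'_{ij}(q_j-q_i)+S^{-2}\qquad\text{if }\delta(i)=d-1 .
\end{equation}
The claim with $r=d-1$, together with \eqref{boot}, gives
\begin{equation}\label{orders}
\tilde\xi_b\in S^{-2d},\qquad\tilde\eta_b\in S^{1-2d}\qquad\forall\,b\in\cB .
\end{equation}

We now identify the leading term of $\tilde\eta_b$. Let
$\varepsilon=\rho/\mu\ge1/\mu$. Write $O_q(\vartheta)$ for a function whose
$q$-derivatives of every order are $O(\vartheta)$. Then $\cI$ maps $O_q(\vartheta)$
into $O_q(\vartheta/\mu)$. Let $A$ be a fixed smooth function of the angles of depth
less than $d$, let $h$ be a fixed smooth function with mean zero, and let
$\delta(i)<d$ and $j\in J$. Every harmonic $k$ of $A\,h(q_j-q_i)$ has $k_j\ne0$ and
$k\cdot p=k_j\omega_j+O(|k|\rho)$. Also $|\omega_j|>2\mu$. Hence
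\[
\cI\bigl[A\,h(q_j-q_i)\bigr]=\omega_j^{-1}A\,h^{[1]}(q_j-q_i)+O_q(\varepsilon/\mu).
\]
We apply this $2d-1$ times, starting from \eqref{start} and using \eqref{boot} and
\eqref{rec}. The result is
\begin{equation}\label{lead}
\tilde\eta_b=G_b+O_q(\varepsilon\mu^{1-2d}),\qquad
G_b=\sum_{(i,j)\in\fF(b,J)}A_{bi}\,\omega_j^{1-2d}\,(W'_{ij})^{[2d-1]}(q_j-q_i).
\end{equation}

\smallskip\noindent\emph{Step 4: the correctors.}
In the new coordinates, $\partial_{p_b}$ becomes
$Y_bf=\{f,q_b+\xi_b\}=\partial_{p_b}f+\{f,\xi_b\}$, and $\cL$ becomes $\cA+\cL_1$,
where
\[
\cL_1f=\{\bar U+\tilde U,f\}+\sum_b\bigl[(\tau_b-\gamma_b(p_b+\eta_b))Y_bf
+\gamma_bT_bY_b^2f\bigr].
\]
We write $\hat\cH$ for $\cH$ in these coordinates. The operator $Y_b$ maps $S^a$
into $S^{a-1}$, and $p_b+\eta_b\in S^1$. So $\cL_1$ maps $S^a$ into itself. If we
drop $\tilde U$ and replace $\xi_b$ and $\eta_b$ by their averages, we obtain an
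operator that commutes with $\avg\cdot$. By \eqref{orders}, its difference from
$\cL_1$ maps $S^a$ into $S^{a-2d}$. Hence
\begin{equation}\label{off}
\avg{\cL_1u}\in S^{a-2d}\qquad\text{for every oscillating }u\in S^a .
\end{equation}

Split the energy into the slow function
$H_\Lambda=\frac12|\Pi_\Lambda p|^2+\bar U$ and the remainder
\[
F_0=\hat H-H_\Lambda=\tfrac12|\omega|^2+\tilde U .
\]
Since $\omega\cdot\nabla_qH_\Lambda=0$, we have
$\{\hat H,F_0\}=-\{\tilde U,H_\Lambda\}\in S^{1-4D}$. Let $g_b=Y_bF_0$. As
$\omega_b=0$, we have $g_b=\omega\cdot\nabla_q\xi_b+Y_b\tilde U$, and so
$\avg{g_b}\in S^{-4D-1}$. We also have $g_b=p_b+\eta_b-Y_bH_\Lambda$, and so
$\tilde g_b=\tilde\eta_b-\{H_\Lambda,\tilde\xi_b\}$. By \eqref{orders} and
\eqref{lead},
\[
g_b\in S^{1-2d},\qquad\tilde g_b=G_b+O_q(\varepsilon\mu^{1-2d}).
\]
Consequently
\[
\hat\cH F_0=\{\hat H,F_0\}+\sum_b\bigl[(\tau_b-\gamma_b(p_b+\eta_b))g_b
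+\gamma_bT_bY_bg_b+\beta\gamma_bT_bg_b^2\bigr]\in S^{2-2d}.
\]
We average this identity. Up to terms in $S^{-4D}$, the average of $\tau_bg_b$
vanishes, that of $(p_b+\eta_b)g_b$ is $\avg{\tilde\eta_b\tilde g_b}$, that of
$g_b^2$ is $\avg{\tilde g_b^2}$, and that of $Y_bg_b$ is
$\avg{\{\tilde g_b,\tilde\xi_b\}}\in S^{-4d}$. Therefore
\begin{equation}\label{mean}
\avg{\hat\cH F_0}=-\sum_b\gamma_b(1-\beta T_b)\avg{G_b^2}+O(\varepsilon\mu^{2-4d}).
\end{equation}

Let $h_0\in S^{2-2d}$ be the oscillating part of $\hat\cH F_0$. Recursively, let
$u_m=-\cI h_m$, and let $h_{m+1}$ be the oscillating part of $\cL_1u_m$. Then
$u_m,h_{m+1}\in S^{1-2d-m}$. Put $u=u_0+\dots+u_{2d}\in S^{1-2d}$. Up to tails,
\[
\hat\cH F_0+(\cA+\cL_1)u=\avg{\hat\cH F_0}+\avg{\cL_1u}+h_{2d+1}.
\]
The last two terms are in $S^{1-4d}$, by \eqref{off}. The remaining terms of
$\hat\cH(F_0+u)$ are multiples of $g_bY_bu$ and $(Y_bu)^2$, which are also in
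$S^{1-4d}$. Thus $\hat\cH(F_0+u)$ is again given by the right side of \eqref{mean}.

\smallskip\noindent\emph{Step 5: conclusion.}
Take $b$ from Assumption~\ref{A} for the set $J$, and fix $(i,j)\in\fF(b,J)$. The
subspace $\Lambda^\perp$ is rational, and it is not contained in $e_{j'}^\perp$ for
any $j'\in J$. So there is $n\in\Lambda^\perp\cap\Z^N$ with $n_{j'}\ne0$ for all
$j'\in J$. The entries of $n$ at sites of depth less than $d$ vanish. Applying
Lemma~\ref{L1} to $t\mapsto G_b(q+tn,p)$, and then averaging, we get
\[
\avg{G_b^2}\ge c\,A_{bi}^2\,\omega_j^{2-4d}.
\]
Also $|G_{b'}|\le C\mu^{1-2d}$ for every bath $b'$.

Define $F_\Lambda=(F_0+u)\circ\Phi^{-1}$. The map $\Phi^{-1}$ moves $q$ by
$O(\mu^{-2})$ and $p$ by $O(\mu^{-1})$. On $\cO_\Lambda$, this changes
$|\Pi_\Lambda p|^2$ by $O(1)$ and $A_{bi}^2\omega_j^{2-4d}$ by $O(\mu^{-4d})$. Since
$F_0+u=\hat H-H_\Lambda+u$ and $Y_{b'}(F_0+u)\in S^{1-2d}$, we obtain \eqref{P1a}
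and \eqref{P1b}.
\end{proof}

\subsection{Gluing the blocks}
Let $\lambda$ be large. For $1\le r\le N$ define
\[
\sigma_r=\bigl(4D(N+1)+1\bigr)^{-r},\qquad\ell_r=\lambda^{1-\sigma_r},
\]
and put $\ell_0=0$, $\sigma=\sigma_N$ and $K=\lambda^\sigma$. Let $\fL$ consist of
$\{0\}$ and of all subspaces spanned by the $e_b$, $b\in\cB$, together with any set
of integer vectors of length at most $K$. Then $|\fL|\le\lambda^C$. For
$\Lambda\in\fL$ of dimension $r$, define the score
\[
\phi_\Lambda(p)=\tfrac12\bigl(\ell_r^2-|\Pi_\Lambda p|^2\bigr),
\qquad\text{and let}\qquad
\phi_*=\max_{\Lambda\in\fL}\phi_\Lambda\in[0,\ell_N^2/2].
\]
We say that $\Lambda$ is \emph{active} at $p$ if
$\phi_\Lambda(p)\ge\phi_*(p)-\ell_1^2/4$.

If $1\le r<N$, set $\rho=2\ell_r$ and $\mu=K^{-N}\ell_{r+1}/9$. Then
$\lambda^{1-(N+1)\sigma_{r+1}}/9\le\mu\le\lambda$. For large $\lambda$, these numbers
make $\Lambda$ a block with $s=\sigma$, and $\mu\ge\lambda^{1/2}$. If its depth is
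$d$, the choice of $\sigma_r$ gives
\begin{equation}\label{err}
\rho\mu^{1-4d}\le C\lambda^{2-4d-\sigma_r+4D(N+1)\sigma_{r+1}}
\le C\lambda^{2-4d-\sigma}.
\end{equation}

\begin{lemma}\label{L4}
Let $\lambda$ be large, let $\Lambda\in\fL$ have dimension $r$ and be active at $p'$,
and let $|p-p'|\le1$. If $r=0$, then $\sum_bp_b^2\ge\ell_1^2/4$. If $r\ge1$, then
$|\Pi_\Lambda p|\le2\ell_r$. If $1\le r<N$, then $(q,p)\in\cO_\Lambda$ for all $q$.
\end{lemma}

\begin{proof}
If $r=0$, comparison with the span of the $e_b$ gives
$\sum_b(p_b')^2\ge\ell_1^2/2$. If $r\ge1$, comparison with $\{0\}$ gives
$|\Pi_\Lambda p'|^2\le\frac32\ell_r^2$. This proves the first two assertions.

Let $1\le r<N$ and $k\in\Z^N\setminus\Lambda$ with $|k|\le K$. Put
$k^\perp=k-\Pi_\Lambda k$ and $\omega'=p'-\Pi_\Lambda p'$. Comparison with
$\Lambda+\R k\in\fL$ gives
\[
\frac{(k\cdot\omega')^2}{|k^\perp|^2}\ge\ell_{r+1}^2-\ell_r^2-\tfrac12\ell_1^2
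\ge\tfrac14\ell_{r+1}^2 .
\]
Choose a basis $k_1,\dots,k_r$ of $\Lambda$ made of integer vectors of length at
most $K$. The Gram determinant of $k_1,\dots,k_r,k$ is a positive integer, and it is
at most $K^{2r}|k^\perp|^2$. Hence $|k^\perp|\ge K^{-N}$, and
$|k\cdot\omega|\ge\frac92\mu-K\ge3\mu$.
\end{proof}

For $\Lambda\ne\{0\}$, let $\chi_\Lambda(p)\in[0,1]$ be smooth, equal to $1$ near the
set where $\Lambda$ is active, and supported within distance $1$ of that set. By
mollifying an indicator, we can arrange that its first two derivatives are bounded
by $C$. Put $\chi_{\{0\}}=1$.

\begin{proposition}\label{P2}
For each $m\in\{1,\dots,D\}$ there are $c,C>0$ such that, for every sufficiently
large $\lambda$, there is $F^\lambda\in C^2(\Omega)$ with the following properties.
\begin{enumerate}
\item[(a)] $|F^\lambda-H|\le\lambda^{2-2\sigma}$, and
$|\partial_{p_b}F^\lambda|\le C(1+|p_b|)$ for $b\in\cB$.
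\item[(b)] $\cH F^\lambda\le C\lambda^{-2}$ on $\Omega$, and
$\cH F^\lambda\le C\lambda^{-2-4d}$ on $\{M_d\le\lambda\}$ for $1\le d\le m$.
\item[(c)] $\cH F^\lambda\le-c\lambda^{2-4d}$ on
$\{\lambda^{1-\sigma/2}\le M_d\le\lambda\}$ for $1\le d\le m$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $m$. Steps 3 and 4 are needed only when $m\ge2$.

\smallskip\noindent\emph{Step 1: reduction to one block.}
Put $\hat F_{\{0\}}=H$ and $\hat F_{\R^N}=\ell_N^2/2$. For every other
$\Lambda\in\fL$, of depth $d$, we construct below a $C^2$ function $\hat F_\Lambda$
such that, on the support of $\chi_\Lambda$,
\begin{gather}
\hat F_\Lambda=H+\phi_\Lambda+O(1),\qquad
|\partial_{p_b}\hat F_\Lambda|\le C(1+|p_b|),\label{Q1}\\
\cH\hat F_\Lambda\le C\lambda^{2-4d},\label{Q2}\\
\cH\hat F_\Lambda\le-c\lambda^{2-4d}\quad\text{if }d\le m\text{ and }M_d\le\lambda .
\label{Q3}
\end{gather}
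Note that \eqref{Q1} also holds for $\{0\}$ and $\R^N$. Define
\[
F^\lambda=\beta^{-1}\log\sum_{\Lambda\in\fL}\chi_\Lambda e^{\beta\hat F_\Lambda}.
\]
A subspace of maximal score is active, so $F^\lambda=H+\phi_*+O(\log\lambda)$. Since
$\ell_1^2\ge\lambda$, an inactive $\Lambda$ has weight
$e^{\beta(\hat F_\Lambda-F^\lambda)}\le Ce^{-\beta\lambda/4}$. Property (a) follows.

For $\Lambda\ne\{0\}$, we have $|p_b|\le2\lambda$ on the support of $\chi_\Lambda$.
So every bracket in \eqref{patch} is at most $C\lambda$, and
\begin{equation}\label{mix}
\cH F^\lambda\le\sum_{\Lambda\text{ active}}w_\Lambda\,\cH\hat F_\Lambda
+\lambda^Ce^{-\beta\lambda/4},\qquad
w_\Lambda\ge0,\quad\tfrac12\le\sum_{\Lambda\text{ active}}w_\Lambda\le1 .
\end{equation}
If $\{0\}$ is active, then $\cH H\le-1$, by \eqref{HH} and Lemma~\ref{L4}. Also
$\cH\hat F_{\R^N}=0$. So \eqref{Q2} gives the first part of (b). On
$\{M_d\le\lambda\}$, blocks of depth at most $d$ contribute negatively by
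\eqref{Q3}, and deeper blocks contribute at most $C\lambda^{-2-4d}$. This gives the
second part of (b).

Finally, let $M_d\ge\lambda^{1-\sigma/2}>2\ell_N$. By Lemma~\ref{L4}, no active
subspace contains $e_i$ for all $i$ of depth at most $d$. So every active subspace
is either $\{0\}$ or a block of depth at most $d$. Now (c) follows from \eqref{Q3}
and \eqref{mix}.

\smallskip\noindent\emph{Step 2: blocks with $d=1$ or $d>m$.}
For any block, take $F_\Lambda$, $b$, $i$ and $j$ from Proposition~\ref{P1}. If
$M_d\le\lambda$, then $|\omega_j|\le M_d+\rho\le2\lambda$. With $c_1=2^{2-4D}c_0$, we
get from \eqref{P1b} and \eqref{err} that
\begin{equation}\label{raw}
\cH F_\Lambda\le\lambda^{2-4d}\bigl(-c_1A_{bi}^2\,\mathbf 1_{\{M_d\le\lambda\}}
+C\lambda^{-\sigma}\bigr).
\end{equation}
If $d=1$, then $A_{bi}=A_{bb}=1$. So for $d=1$, and for $d>m$, the function
$\hat F_\Lambda=F_\Lambda+\ell_r^2/2$ satisfies \eqref{Q1}--\eqref{Q3}, where
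$r=\dim\Lambda$.

\smallskip\noindent\emph{Step 3: dissipation at lower scales.}
Let $2\le d\le m$. In this step and the next, $F^\nu$ denotes the function provided
at scale $\nu$ by the proposition with $d-1$ in place of $m$. In this step, $c$ and
$C$ are its constants. Put $L=2+4Cd/c$, let $\nu_0$ be a large constant, and let
$\mathcal N$ be the set of numbers $\nu_0L^n\le L\lambda$ with $n\in\{0,1,\dots\}$.
We claim that on $\{M_{d-1}\le\lambda\}$
\begin{equation}\label{budget}
\Sigma:=\sum_{\nu\in\mathcal N}\nu^{4d-5}\,\cH F^\nu\le
\begin{cases}1&\text{if }M_{d-1}\le\nu_0,\\-1&\text{if }M_{d-1}>\nu_0.\end{cases}
\end{equation}
By (b), a term with $\nu\ge M_{d-1}$ is at most $C\nu^{-3}$. The sum of these bounds
is at most $1$ if $\nu_0$ is large. This proves the first case.

Let $M_{d-1}>\nu_0$. For each $l\in\{1,\dots,d-1\}$ with $M_l>\nu_0$, let $\nu_l$ be
the least element of $\mathcal N$ with $\nu_l\ge M_l$, and put
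$y_l=\nu_l^{4(d-l)-3}\ge\nu_0$. For large $\nu_0$ we have
$M_l\ge\nu_l/L\ge\nu_l^{1-\sigma/2}$. So, by (c), the term with $\nu=\nu_l$ is at
most $-cy_l$.

Now consider a term with $\nu<M_{d-1}$, and let $l\ge1$ be the least index with
$M_l>\nu$. Then $\nu\le\nu_l/L$. By (b), the term is at most $C\nu^{4(d-l)-3}$. The
exponent is at least $1$, so for a given $l$ these bounds sum to at most $2Cy_l/L$.
Let $y=\max_ly_l$. We use the negative bound for one term that attains this maximum,
and the positive bounds for all other terms. This gives
\[
\Sigma\le-cy+\frac{2Cd}{L}\,y+1\le-\frac c2\,\nu_0+1\le-1
\]
for large $\nu_0$, and proves \eqref{budget}. We now fix $\nu_0$.

\smallskip\noindent\emph{Step 4: blocks with $2\le d\le m$.}
Let $F'=F_\Lambda-c_1\lambda^{2-4d}\psi_{bi}$. By Lemma~\ref{L3} and \eqref{P1a},
\[
\cH F'=\cH F_\Lambda+c_1\lambda^{2-4d}\bigl(A_{bi}^2-\kappa\psi_{bi}\bigr)
+O(\lambda^{2-4d}\mu^{-1}).
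\]
Hence, by \eqref{raw}, we have $\cH F'\le C\lambda^{2-4d}$ on the support of
$\chi_\Lambda$, and
\[
\cH F'\le\lambda^{2-4d}\bigl(-c_1\kappa\psi_{bi}+C\lambda^{-\sigma}\bigr)
\qquad\text{if }M_d\le\lambda .
\]
There are finitely many pairs $(b,i)$. So by Lemma~\ref{L3} there is a constant
$c_2>0$ such that $c_1\kappa\psi_{bi}\ge4c_2$ on $\{M_{d-1}\le\nu_0\}$. Put
\[
\theta_\nu=c_2\lambda^{2-4d}\nu^{4d-5},\qquad
\theta=\sum_{\nu\in\mathcal N}\theta_\nu=O(\lambda^{-3}),
\]
and define
\[
\hat F_\Lambda=(1-\theta)F'+\sum_{\nu\in\mathcal N}\theta_\nu F^\nu+\tfrac12\ell_r^2 .
\]
Since $F^\nu-F'=O(\lambda^2)$, we have \eqref{Q1}. On the support of $\chi_\Lambda$
we have $M_{d-1}\le\rho\le\lambda$, so \eqref{budget} applies. By convexity,
\[
\cH\hat F_\Lambda\le(1-\theta)\,\cH F'+c_2\lambda^{2-4d}\,\Sigma ,
\]
which gives \eqref{Q2}. Let $M_d\le\lambda$. The right side is at most
$\lambda^{2-4d}(-3c_2+o(1))$ if $M_{d-1}\le\nu_0$. It is at most
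$\lambda^{2-4d}(-c_2+o(1))$ otherwise, because $\psi_{bi}\ge0$. This proves
\eqref{Q3}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
We use Proposition~\ref{P2} with $m=D$, and glue over dyadic energy shells. Let
$\varsigma=\sigma/2$ and $f(E)=E-E^{1-\varsigma}$. This function is strictly convex.
Let $f_n$ be the affine function tangent to $f$ at $4^n$. Its slope lies in
$(\frac12,1)$ for large $n$. Let $\chi$ be a smooth function with values in $[0,1]$,
equal to $1$ near $[\frac1{16},16]$ and supported in $[\frac1{32},32]$. With
$\lambda_n=2^{n+3}$ and $n_0$ large, define
\[
V=1+\sum_{n\ge n_0}\chi(4^{-n}H)\,e^{\beta F_n},\qquad F_n=f_n(F^{\lambda_n}).
\]
At most six terms of the sum are nonzero at any point. On the support of the $n$th
term, $\lambda_n^{1-\sigma/2}\le M_D\le\lambda_n$. By (a), (c) and the convexity of
$\cH$, we have there
\[
F_n=f_n(H)+O(H^{1-2\varsigma})=H+O(H^{1-\varsigma}),\qquad
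\cH F_n\le-cH^{1-2D}.
\]
The first part of \eqref{lyap} follows.

Let $H$ be large, and suppose that $16\le4^{-n}H\le32$. The function $f_{n+1}-f_n$
is increasing, and at $4^{n+1}$ it equals $f-f_n=c\,4^{n(1-\varsigma)}$. Hence
$F_{n+1}\ge F_n+cH^{1-\varsigma}$, while $\chi(4^{-n-1}H)=1$. If
$\frac1{32}\le4^{-n}H\le\frac1{16}$, the same holds with $n-1$ in place of $n+1$. So
in \eqref{patch}, the constant term and the terms with
$4^{-n}H\notin[\frac1{16},16]$ have weight at most $\exp(-cH^{1-\varsigma})$. By (a),
their brackets are bounded above by a power of $H$. The cutoffs of all other terms
equal $1$ near the point. Therefore $\cL V\le-cH^{1-2D}V$ for large $H$, which
completes the proof of \eqref{lyap}.

By \eqref{lyap}, $\cL V\le C\mathbf 1_\cK-\varphi(V)$, where
$\varphi(v)=cv(2D+\log v)^{1-2D}$ is increasing and concave on $[1,\infty)$. We use
the following result of Douc, Fort and Guillin \cite[Theorems 3.2 and 3.4]{DFG}.
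Suppose that such an inequality holds with $\cK$ compact and petite, and that some
skeleton chain is irreducible. Then there is a unique invariant probability measure
$\pi$, the function $\varphi(V)$ is $\pi$-integrable, and
\[
\|P^t(x,\cdot)-\pi\|_{\TV}\le\frac{CV(x)}{\varphi(\Psi^{-1}(t))},\qquad
\Psi(v)=\int_1^v\frac{du}{\varphi(u)} .
\]
The hypotheses are verified in Proposition~\ref{PA}. In our case
$\varphi(\Psi^{-1}(t))\ge c\exp(ct^{1/(2D)})$. Using a slightly smaller value of
$\beta$ gives \eqref{rate}, and using a slightly larger one gives
$\int e^{\beta H}d\pi<\infty$. The density is smooth by Lemma~\ref{L2} and
H\"ormander's theorem \cite{Hor}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C1}]
It suffices to show that the whole family $(W_e)_{e\in\cE}$ is independent for almost
every $(u,v)$. Indeed, its members are then nonconstant, and in Assumption~\ref{A} we
may take for $b$ any bath nearest to a site of $J$.

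Fix nonzero integers $(n_e)$, an edge $e_0$, and the couplings $W_e$ for $e\ne e_0$.
A linear relation in which $W_{e_0}'$ has a nonzero coefficient can be written as
\[
W_{e_0}'(t)=\sum_{e\ne e_0}c_eW_e'\Bigl(\frac{n_e}{n_{e_0}}t+\theta_e\Bigr)
\qquad\forall\,t\in\R .
\]
Integrate against $\cos mt$ and $\sin mt$ over $[0,2\pi]$, for $1\le m\le|\cE|$. This
expresses the $2|\cE|$ coefficients $(u_{e_0,m},v_{e_0,m})$ as smooth functions of
the $2|\cE|-2$ parameters $(c_e,\theta_e)$. So these coefficients lie in a null set.
The set of $(u,v)$ for which such a relation exists is $\sigma$-compact, and it is
null by Fubini's theorem. There are countably many choices of $(n_e)$ and $e_0$,
which completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{T2}}\label{S5}

The upper bound follows from \eqref{rate}. For the lower bound, fix a site $j$ of
depth $D$ and a number $s\in(0,\varsigma)$. Let $\lambda=\sqrt E$, and start the
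process at $x=(0,\lambda e_j)$, so that $H(x)\le E$ for large $E$. The choices
\[
\Lambda=e_j^\perp,\qquad K=\lambda^{s/2},\qquad\rho=\lambda^{1-s},\qquad\mu=\lambda/6
\]
define a block of depth $D$, with $s/2$ in place of $s$ in Definition~\ref{D2}. Its
domain is $\cO_\Lambda=\{|\Pi_\Lambda p|\le\rho,\ |p_j|\ge\lambda/2\}$. Let
$F_\Lambda$ be given by Proposition~\ref{P1}. Let $\mathfrak t$ be the first time at
which one of the following occurs:
\begin{enumerate}
\item[(i)] $H(X_t)=H(x)+\rho^2/8$;
\item[(ii)] $F_\Lambda(X_t)=F_\Lambda(x)-\rho^2/8$;
\item[(iii)] $X_t\in\partial\cO_\Lambda$.
\end{enumerate}
Up to time $\mathfrak t$, it follows from \eqref{P1a} that
\[
\tfrac12|\Pi_\Lambda p|^2\le\tfrac14\rho^2+C,\qquad
\tfrac12p_j^2\ge\tfrac12\lambda^2-\tfrac18\rho^2-C .
\]
So (iii) does not occur at time $\mathfrak t$ when $\lambda$ is large.

For large $\lambda$ the set $\cO_\Lambda$ does not meet $\cK$, so
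$V(X_{t\wedge\mathfrak t})$ is a supermartingale. By \eqref{lyap}, the probability
that $\mathfrak t<\infty$ and (i) occurs is at most
\[
\exp\bigl(-\beta\lambda^{2-2s}/8+C\lambda^{2-2\varsigma}\bigr),
\]
which tends to zero.

By \eqref{P1a} and \eqref{P1b}, both $|\cL F_\Lambda|$ and
$\Gamma(F_\Lambda,F_\Lambda)$ are at most $C\lambda^{2-4D}$ on $\cO_\Lambda$. Let
$t_\lambda=\lambda^{4D-3s}$. On $[0,t_\lambda\wedge\mathfrak t]$, the drift of
$F_\Lambda(X_t)$ and the quadratic variation of its martingale part are both
$O(\lambda^{2-3s})=o(\rho^2)$. By Doob's inequality, the probability that
$\mathfrak t\le t_\lambda$ and (ii) occurs tends to zero.

Thus, with probability tending to one, $|p_j(t)|\ge\lambda/2$ for all
$t\le t_\lambda$. On the other hand, $\pi(|p_j|\ge\lambda/2)\to0$. Hence
$t_{\rm rel}(E)\ge t_\lambda=E^{2D-3s/2}$ for large $E$. Since $s$ can be arbitrarily
small, the lower bound follows.

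Finally, \eqref{rate} with an exponent $\vartheta$ in place of $1/(2D)$ implies
$t_{\rm rel}(E)\le CE^{1/\vartheta}$. This forces $\vartheta\le1/(2D)$.\qed

\appendix
\section{Irreducibility}\label{App}

The comparison with an equilibrium system below is due to Hairer \cite{Hai}; see
also \cite{CEHR}.

\begin{proposition}\label{PA}
Under Assumption~\ref{A}, the chain with kernel $P^1$ is irreducible with respect to
Lebesgue measure, and every compact set is petite.
\end{proposition}

\begin{proof}
By Lemma~\ref{L2} with $l=D$, the parabolic H\"ormander condition holds everywhere.
So the transition densities are smooth, and $P^1$ is strong Feller.

Let $Q$ be the time-one kernel of \eqref{sde} with $(\gamma_b,T_b,\tau_b)$ replaced
by $(\gamma_bT_b,1,0)$. It is also strong Feller, and it preserves the probability
measure $\mathfrak m$ with density proportional to $e^{-H}$. The two equations have
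the same noise. Their drifts differ by affine functions of the $p_b$, in the
directions of the noise. By Girsanov's theorem, $Q^n(x,\cdot)$ and $P^n(x,\cdot)$ are
equivalent.

Let $A$ have positive Lebesgue measure, and let
$Z=\{x\colon Q^n(x,A)=0\text{ for all }n\ge1\}$. This set is closed, and $Q(x,Z)=1$
for $x\in Z$. The invariance of $\mathfrak m$ then gives
$\int_{Z^c}Q(x,Z)\,d\mathfrak m=0$. By continuity, $Q(\cdot,Z)=0$ on the open set
$Z^c$. So $\mathbf 1_Z=Q(\cdot,Z)$ is continuous, and $Z$ is empty or equal to
$\Omega$. The latter is impossible because $\mathfrak m(A)>0$. Hence $Q$ and $P^1$
are irreducible. For an irreducible strong Feller chain, all compact sets are petite
\cite[Chapter~6]{MT}.
\end{proof}

\end{document}
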